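\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\Sp{\mathbb{S}}
\def\ep{\varepsilon}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\cald}{\mathcal{D}}

\begin{document}

\title{Linear sections of Grassmannians and stable rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general linear section of codimension $c$ of the Grassmannian $\Gr(k,N)$, $2 \leq k \leq N/2$,
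is rational for $c \leq N-k$, and is a Fano variety for $c<N$.
We prove that a very general section of positive dimension is not stably rational,
nor even retract rational, if $c \geq N-k+5\sqrt{k}+300\log_2 N$.
This determines asymptotically the Fano index at which rationality is lost, provided that $k/\log N \to \infty$.
We obtain the corresponding result for spinor varieties.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the rationality problem for linear sections of Grassmannians over $\C$.

\vspace{3mm}

Let $\Gr(k,N)$ be the Grassmannian of $k$-dimensional subspaces of $\C^N$ in its Pl\"ucker embedding,
where $2 \leq k \leq N/2$.
Let $X$ be its intersection with $c$ general hyperplanes, and assume $\dim X>0$.
Then $\omega_X \cong \calo_X(c-N)$.
Thus $X$ is a Fano variety when $c<N$, and we call $N-c$ its \textit{index}.
The Pl\"ucker coordinates are affine linear in each row of a $k \times (N-k)$ matrix.
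Solving the equations for one row, one sees that $X$ is rational if $c \leq N-k$
(see Lemma \ref{rational}).
The problem is to decide what happens for
\[
N-k<c<N,
\]
that is, for the indices $1,\ldots,k-1$.

The classical example is the section of $\Gr(2,6)$ of codimension five.
Fano showed that it is birational to a cubic threefold.
Hence it is irrational by Clemens and Griffiths \cite{CG},
and a very general one is not stably rational by Engel, de Gaay Fortman and Schreieder \cite{EGS}.
Bolognesi, Ciliberto and Verra study the sections of index one of $\Gr(2,N)$ in \cite{BCV1},
and the rational parametrization in the borderline case $c=N-k$ in \cite{BCV2}.

\vspace{2mm}
For equations of higher degree much more is known,
thanks to the specialization method of Voisin \cite{Vo} and Colliot-Th\'el\`ene and Pirutka \cite{CP}.
After the logarithmic bound of Schreieder \cite{Sc},
very general hypersurfaces in projective space of any positive dimension were shown to be stably irrational
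by Hotchkiss \cite{Ho} in degree at least five,
and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} in degree four.
Non-linear hypersurfaces in Grassmannians are treated by Yoshino \cite{Yo} and by Lange and Zhang \cite{LZ}.
These results do not apply to linear sections.

We prove that, for large Grassmannians, the elementary construction above is nearly optimal.

\begin{thm}[Part of Theorem \ref{main thm}]\label{main Gr}
Let $2 \leq k \leq N/2$, and let $c<k(N-k)$ be an integer with
\[
c \geq N-k+5\sqrt{k}+300\log_2 N .
\]
Then a very general linear section of $\Gr(k,N)$ of codimension $c$ is not retract rational.
In particular, it is not stably rational.
\end{thm}

Thus a very general section is rational if its index is at least $k$,
and is stably irrational if its index is at most $k-5\sqrt{k}-300\log_2N$.
The ratio of the two bounds tends to $1$ as $k/\log N \to \infty$.
We do not decide the indices in between,
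and the theorem gives no Fano examples when $k \leq 300 \log_2 N$.

\vspace{2mm}
Let us outline the proof.
In an affine cell of the Grassmannian we place a product $Z$ of about $2\log_2N$ affine elliptic curves,
and we consider linear sections which contain $Z$.
Rescaling the coordinates transverse to the span of $Z$ degenerates the equations to their initial forms.
Apart from the equations of $Z$, these are linear and quadratic forms over $K=\C(Z)$.
Suppose that they have no non-zero common zero over $K$.
Then, over the field of Puiseux series with coefficients in $K$,
a rational curve which starts near the generic point of $Z$ cannot get away from it.
It cannot move along $Z$, because $Z$ contains no rational curves,
and it cannot escape transversally, because the direction of escape would be a common zero.
So there is more than one $R$-equivalence class, and this rules out retract rationality.

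The main task is to find such forms in small number.
The quadratic forms at our disposal are combinations of $2 \times 2$ minors,
and they vanish on all matrices of rank one.
Because of this, Springer's theorem shows that a single quadratic form is in general of no use
(see Remark \ref{springer}).
We use about $\sqrt{k}$ of them.
We colour the entries of the matrix by elements of finite abelian groups,
mainly of a group $\Gamma=\Z/b \times (\Z/2)^a$,
and we write down one linear form for each colour $\gamma$ and one quadratic form for each value of $2\gamma$.
A valuation of $K$ separates the colours and shows that there is no common zero.
Rounding the number of columns up to $|\Gamma|$ costs fewer than $2^a$ equations,
and the quadratic forms cost $|2\Gamma| \leq b$ equations.
Balancing the two gives the term $\sqrt{k}$.

Several ingredients have precedents.
Degenerating a linear series to its initial terms in one chart, with no degeneration of the whole variety,
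is the method of Ito \cite[Section 5]{It} for Seshadri constants.
Degenerations of affine charts are applied to rationality questions in \cite{LZ},
and anisotropic quadrics with monomial coefficients are central to \cite{Sc}.
Specialization of $R$-equivalence is due to Madore and Koll\'ar (see \cite{Ko}).
We prove the version we need with Gauss valuations,
which are also combined with a curve of genus one in \cite[Section 3]{UT}.
Colourings of matrices by $(\Z/2)^a$ are familiar from the theory of sums of squares formulas \cite{Yu}.

\vspace{3mm}
Minors are special Pfaffians, and the proof works equally well for all Pfaffians.
Let $\Sp_n$ be the spinor variety,
that is, one component of the variety of maximal isotropic subspaces of a non-degenerate quadratic form on $\C^{2n}$,
in its half-spin embedding.
It has dimension $n(n-1)/2$ and canonical bundle $\calo(2-2n)$.
For linear sections of $\Sp_5$, see Kuznetsov \cite{Ku}.

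\begin{thm}[Part of Theorem \ref{main thm}]\label{main S}
Let $n \geq 5$, and let $X$ be a very general linear section of $\Sp_n$ of codimension $c<n(n-1)/2$.
Then $X$ is rational if $c \leq n-1$,
and $X$ is not retract rational if $c \geq n+5\sqrt{n}+300\log_2 (2n)$.
\end{thm}

\vspace{2mm}
Section 2 fixes the terminology.
In Section 3, we prove a criterion for irrationality in terms of initial forms.
In Section 4, we produce initial forms of minors and Pfaffians.
In Section 5, we construct the colourings and prove the two theorems.

\section{Notations and conventions}

Varieties are defined over $\C$ unless another field is mentioned.
A \textit{very general} member of a family is one outside a suitable countable union of proper closed subsets of the parameter space.

For $\lambda \in \Q^s$, the vector $\lfloor \lambda \rfloor \in \Z^s$ is obtained by rounding down each coordinate.
We order $\Q^s$ lexicographically.
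For a non-zero rational function $f$ of one variable, $\deg f$ means $-\ord_{\infty} f$.

A variety $X$ over a field is \textit{retract rational} if the identity of some dense open subset of $X$
factors through an open subset of a projective space.
Stably rational varieties are retract rational, and retract rational varieties are unirational.

For a projective variety $X$ over a field $F$,
\textit{$R$-equivalence} is the equivalence relation on $X(F)$ generated by
$\phi(0) \sim \phi(\infty)$ for all $F$-morphisms $\phi:\P^1_F \to X$.
In characteristic zero, a birational morphism of smooth projective varieties
induces a bijection on the sets of $R$-equivalence classes \cite[Proposition 10]{CS}.
The following consequence is well known.

\begin{lem}\label{R-trivial}
Let $X$ be a smooth projective retract rational variety over an algebraically closed field $\Omega$ of characteristic zero.
Then $X(F)$ is a single $R$-equivalence class for every field $F \supset \Omega$.
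\end{lem}

\begin{proof}
Resolving first the retraction and then its section,
we obtain morphisms $X' \to Y \to X$ of smooth projective varieties such that $Y$ is rational and $X' \to X$ is birational.
The bijection $X'(F)/R \to X(F)/R$ factors through the one-point set $Y(F)/R$.
\end{proof}

\section{Initial forms of linear series}

In this section, $M$ is a smooth projective variety
and $W$ is the space of sections of a very ample line bundle on $M$.
We assume that $M$ has an open subset $\A^p \times \A^v$,
with coordinates $y=(y_1,\ldots,y_p)$ and $z=(z_1,\ldots,z_v)$.
Trivializing the line bundle there, we regard $W$ as a subspace of $\C[y,z]$.
We also assume that $z_1,\ldots,z_v \in W$.

\begin{defn}\label{def of initial}
For $j \geq 0$, let $\ini_j(W)$ be the vector space of polynomials $g \in \C[y,z]$ which are homogeneous of degree $j$ in $z$
and satisfy
\[
f \equiv g \mod (z_1,\ldots,z_v)^{j+1}
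\]
for some $f \in W$. We call such an $f$ a \textit{lift} of $g$.
\end{defn}

\begin{defn}\label{def of system}
An \textit{anisotropic system} for $W$ consists of elements
\[
g_1,\ldots,g_{r_0} \in \ini_0(W), \quad
\ell_1,\ldots,\ell_{r_1} \in \ini_1(W), \quad
q_1,\ldots,q_{r_2} \in \ini_2(W)
\]
with the following properties.
\begin{itemize}
\item[i)] The subscheme $Z \subset \A^p$ defined by the $g_i$ has codimension $r_0$,
and is isomorphic to a dense open subset of an abelian variety of positive dimension.
\item[ii)] Regarded as forms in $z$ over $K=\C(Z)$, the $\ell_i$ and $q_i$ have no common zero in $K^v \setminus \{0\}$.
\end{itemize}
Its \textit{length} is $r_0+r_1+r_2$.
\end{defn}

Fix an anisotropic system, and let $\eta=(\eta_1,\ldots,\eta_p) \in Z(K)$ be the generic point.
Let
\[
F=\bigcup_{d \geq 1} K((t^{1/d}))
\]
be the field of Puiseux series over $K$, with the valuation $\val$ such that $\val(t)=1$.

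\begin{lem}\label{confinement}
Let $u_1,\ldots,u_{r_2}$ be linear forms in $v$ variables over $\C$.
Let $\calx \subset \A^p \times \A^v \times \A^1$ be a closed subscheme, with coordinates $(y,w,t)$,
on whose fiber over $t=0$ all the polynomials
\[
g_i(y), \qquad \ell_i(y,w), \qquad q_i(y,w)+u_i(w)
\]
vanish.
Let $X$ be a projective variety over $F$ which contains $\calx_F=\calx \otimes_{\C[t]} F$ as an open subscheme.
Then
\[
T=\{ \, (y,w) \in \calx_F(F) \mid \val(y_i-\eta_i)>0, \ \val(w_j) \geq 0 \text{ for all } i,j \, \}
\]
is a union of $R$-equivalence classes of $X(F)$.
\end{lem}

\begin{proof}
Let $\phi:\P^1_F \to X$ be a morphism with $\phi(0) \in T$.
By symmetry, it suffices to show $\phi(\infty) \in T$.
Let $\tau$ be the coordinate on $\P^1_F$.
We regard $y_i$ and $w_j$ as elements of $F(\tau)$ by means of $\phi$.

For $\rho \in \R$, let $\val_{\rho}$ be the Gauss valuation on $F(\tau)$ given by
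\[
\val_{\rho} \Big( \sum_j a_j \tau^j \Big)=\min_j \, (\val(a_j)+j\rho).
\]
If $\rho \in \Q$, its residue field is $K(\sigma)$, where $\sigma$ is the residue of $\tau/t^{\rho}$.
For $f \in F(\tau) \setminus \{0\}$, the function $\rho \mapsto \val_{\rho}(f)$ has the following properties,
which are immediate for polynomials and pass to quotients.
\begin{itemize}
\item[(a)] It is continuous and piecewise affine, with finitely many pieces, each having rational coefficients.
\item[(b)] For $\rho \gg 0$ it equals $\val(a)+\rho \ord_0 f$,
and for $\rho \ll 0$ it equals $\val(a')+\rho \deg f$,
where $a$ and $a'$ are the leading coefficients of $f$ at $0$ and at $\infty$.
\item[(c)] If $\rho \in \Q$, $\val_{\rho}(f)=0$, and $\bar f \in K(\sigma)$ is the residue of $f$,
then the slope is $\ord_0 \bar f$ just to the right of $\rho$, and $\deg \bar f$ just to the left of $\rho$.
\end{itemize}

Call $\rho$ \textit{good} if $\val_{\rho}(y_i-\eta_i)>0$ and $\val_{\rho}(w_j) \geq 0$ for all $i,j$.
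Since $\phi(0) \in T$, all $\rho \gg 0$ are good by (b).
If every $\rho$ is good, then $\phi(\infty) \in T$, again by (b).

Suppose that some real number is not good, and let $\rho$ be the supremum of all such numbers.
By (a), $\rho$ is rational, and all $y_i$ and $w_j$ lie in the valuation ring of $\val_{\rho}$.
Their residues form a $K(\sigma)$-point $(\bar y,\bar w)$ of the fiber of $\calx$ over $t=0$.
In particular $\bar y \in Z(K(\sigma))$.
An abelian variety contains no rational curves, so $\bar y \in Z(K)$.
If $\bar y_i \neq \eta_i$ for some $i$,
then (c) shows that the valuation of $y_i-\eta_i$ remains zero just to the right of $\rho$.
This contradicts the choice of $\rho$. Hence $\bar y=\eta$, and
\[
\ell_i(\eta,\bar w)=0, \qquad q_i(\eta,\bar w)+u_i(\bar w)=0
\]
for all $i$.

Assume that some $\bar w_j$ has a pole at $\sigma=\infty$.
Expand $\bar w=\xi \sigma^d+\cdots$ in descending powers of $\sigma$, with $d>0$ and $\xi \in K^v \setminus \{0\}$.
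Taking the coefficients of $\sigma^d$ and $\sigma^{2d}$ in the two sets of equations,
we get $\ell_i(\eta,\xi)=0$ and $q_i(\eta,\xi)=0$ for all $i$, contrary to ii).
Thus each $\bar w_j$ is zero or has degree at most zero.
By (a) and (c), the valuations of all $w_j$ are non-negative at $\rho$ and just to its left.
The valuations of all $y_i-\eta_i$ are positive near $\rho$, since $\bar y=\eta$.
So $\rho$ and all numbers slightly smaller than $\rho$ are good, a contradiction.
\end{proof}

We can now state the criterion.

\begin{prop}\label{criterion}
Suppose that $W$ has an anisotropic system as in Definition \ref{def of system}, and let
\[
r_0+r_1+r_2 \leq c \leq r_0+v.
\]
Then the common zero locus in $M$ of $c$ very general elements of $W$ is not retract rational.
\end{prop}

\begin{proof}
Note that $\dim M-c \geq \dim Z>0$.
After deleting some of the $\ell_i$, we may assume that they are linearly independent over $K$.
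Set $r=c-r_0-r_1$, so that $r_2 \leq r \leq v-r_1$.
Choose $u_1,\ldots,u_r$ among $z_1,\ldots,z_v$
such that $\ell_1,\ldots,\ell_{r_1},u_1,\ldots,u_r$ are linearly independent over $K$.
Let $\tilde g_i,\tilde \ell_i,\tilde q_i \in W$ be lifts,
and let $f_1,\ldots,f_c \in W \otimes \C[t]$ be the elements
\[
\tilde g_i \ \ (i \leq r_0), \quad
\tilde \ell_i \ \ (i \leq r_1), \quad
\tilde q_i+tu_i \ \ (i \leq r_2), \quad
u_i \ \ (r_2<i \leq r).
\]

Fix a basis of $W$, and a countable algebraically closed subfield $F_0 \subset \C$
over which $M$, the line bundle, this basis and the $f_i$ are defined.
Call a $c$-tuple of sections, over an extension of $F_0$, \textit{generic}
if its coordinates are algebraically independent over $F_0$.
A very general element of $W^c$ is generic.
Take a generic $(h_1,\ldots,h_c) \in W^c$,
and let $\Omega \subset F$ be the algebraic closure of $\C(t)$ in the field of complex Puiseux series.
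Define $X \subset M_{\Omega}$ by
\[
f_i+t^3h_i=0 \qquad (1 \leq i \leq c).
\]
This tuple of equations is generic.
Both $\Omega$ and $\C$ are algebraically closed, and they have the same infinite transcendence degree over $F_0$.
Hence the tuple is carried to any prescribed generic element of $W^c$ by some $F_0$-isomorphism $\Omega \cong \C$.
It follows that $X$ is smooth and irreducible by Bertini's theorem,
and that it is enough to prove that $X$ is not retract rational over $\Omega$.

Substitute $z=tw$, and divide the four groups of equations by $1,t,t^2,t$ respectively.
The results are polynomials in $\C[y,w,t]$. They define a scheme $\calx$ such that $\calx_F$ is open in $X_F$.
At $t=0$ they become
\[
g_i(y), \quad \ell_i(y,w), \quad q_i(y,w)+u_i(w) \ \ (i \leq r_2), \quad u_i(w) \ \ (r_2<i \leq r).
\]
These $c$ polynomials vanish at the $K$-point $(\eta,0)$.
Their differentials there are $dg_i(\eta)$, $\ell_i(\eta,dw)$ and $u_i(dw)$,
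which are linearly independent by i) and the choice of the $u_i$.
By Hensel's lemma, $(\eta,0)$ lifts to a solution over $K[[t]]$, which gives a point $x \in T$.

A non-zero translation of the abelian variety induces a $\C$-automorphism of $K$,
which takes $\eta$ to a point $\eta' \neq \eta$ of $Z(K)$.
The polynomials above have complex coefficients, so they also vanish at $(\eta',0)$ with independent differentials.
Lifting this point, we obtain $x' \in X(F) \setminus T$.
By Lemma \ref{confinement}, $x$ and $x'$ are not $R$-equivalent.
Hence $X$ is not retract rational by Lemma \ref{R-trivial}.
\end{proof}

\section{Linear series of minors and Pfaffians}

We treat Grassmannians and spinor varieties together.
Let $I$ be a totally ordered finite set, and let $\cale$ be a set of two-element subsets of $I$, called \textit{edges},
as in one of the following cases.
\begin{itemize}
\item[(G)] $M=\Gr(k,N)$ with $2 \leq k \leq N/2$, and $m=N-k$.
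The set $I$ consists of $k$ \textit{rows} and $m$ \textit{columns}.
An edge consists of a row and a column.
\item[(S)] $M=\Sp_n$ with $n \geq 5$.
The set $I$ has $n$ elements, and every two-element subset is an edge.
In this case we put $k=m=n$ and $N=2n$.
\end{itemize}

Let $\Lambda$ be the even part of the exterior algebra of $\C^I$.
It is a commutative algebra with the standard basis $\{e_J\}$, where $J$ runs over the subsets of $I$ of even cardinality.
We give $\Lambda$ the symmetric bilinear form for which this basis is orthonormal.
Let $A \subset \Lambda$ be the span of the $e_{\ep}$, $\ep \in \cale$.
The map $\omega \mapsto [\exp \omega]$ identifies $A$ with the standard affine cell of $M$
in its Pl\"ucker or half-spin embedding (see \cite{Ch} for the latter).
Thus $W=H^0(M,\calo(1))$ is the space of polynomials
\[
f_{\varphi}(\omega)=\langle \varphi,\exp \omega \rangle \qquad (\varphi \in \Lambda)
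\]
on $A$.
If $\omega=\sum \omega_{\ep}e_{\ep}$, then
\begin{equation}\label{pfaffian}
f_{e_J}(\omega)=\sum \pm \, \omega_{\ep_1}\cdots \omega_{\ep_j},
\end{equation}
where the sum is over the partitions of $J$ into edges $\ep_1,\ldots,\ep_j$.
This is a Pfaffian in case (S). In case (G) it is zero or, up to sign, a minor.
In particular, $W$ contains all linear forms on $A$.

We record the classical half of the main theorem.

\begin{lem}\label{rational}
A general linear section of $M$ of codimension $c$ is rational
if $c \leq N-k$ in case \textup{(G)}, and if $c \leq n-1$ in case \textup{(S)}.
\end{lem}

\begin{proof}
Fix $i \in I$, which we take to be a row in case (G).
By assumption there are distinct edges $\ep_1,\ldots,\ep_c$ containing $i$.
By \eqref{pfaffian}, the $c$ equations of the section are affine linear in $(\omega_{\ep_1},\ldots,\omega_{\ep_c})$,
with coefficients depending on the other coordinates.
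The determinant of this linear system is non-zero for general equations,
because it is so for the equations $\omega_{\ep_1}=\cdots=\omega_{\ep_c}=0$.
Hence a non-empty open subset of the section is isomorphic to an open subset of an affine space.
The section has positive dimension, so it is irreducible by Bertini's theorem.
\end{proof}

Next we introduce the coordinates $(y,z)$ to which Section 3 will be applied.

\begin{defn}\label{def of marking}
A \textit{marking} of size $p$ is a set of $7p$ pairwise disjoint edges, called \textit{marked edges},
divided into sets $D_1,\ldots,D_p$ of seven edges each.
Put $\delta_{\mu}=\sum_{\ep \in D_{\mu}}e_{\ep}$, and choose one edge $\ep_{\mu} \in D_{\mu}$ for each $\mu$.
Every $\omega \in A$ is uniquely written as
\[
\omega=\sum_{\mu=1}^p y_{\mu}\delta_{\mu}+z, \qquad
z=\sum_{\ep \in \cale}z_{\ep}e_{\ep}, \qquad z_{\ep_1}=\cdots=z_{\ep_p}=0.
\]
The $y_{\mu}$ and the remaining $z_{\ep}$ identify $A$ with $\A^p \times \A^v$, where $v=|\cale|-p$.

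Let $L_{\mu}:\Lambda \to \Lambda$ be multiplication by $\delta_{\mu}$, and let $P_{\mu}$ be its adjoint.
We say that $\varphi \in \Lambda$ is \textit{primitive} if $P_{\mu}\varphi=0$ for all $\mu$.
\end{defn}

Elements of $W$ have degree at most one in each $\omega_{\ep}$.
However, each $y_{\mu}$ occupies seven entries,
and this lets us multiply initial forms by monomials in $y$.
The proof is the usual computation with the Lefschetz $\mathfrak{sl}_2$.

\begin{lem}\label{lifting}
Let $j \in \{0,1,2\}$, and let $\varphi \in \Lambda$ be primitive of degree $2j$.
Then $y^d f_{\varphi}(z) \in \ini_j(W)$ for every $d \in \{0,1,2,3\}^p$.
\end{lem}

\begin{proof}
For an edge $\ep$, let $L_{\ep}$ be multiplication by $e_{\ep}$ and let $P_{\ep}$ be its adjoint.
Then $[P_{\ep},L_{\ep}]e_J=(1-|J \cap \ep|)e_J$,
and operators belonging to disjoint edges commute.
Let $\deg_{\mu}e_J$ be the number of elements of $J$ which lie in an edge of $D_{\mu}$.
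We find that operators with different indices $\mu$ commute, and that
\[
[P_{\mu},L_{\mu}]e_J=(7-\deg_{\mu}e_J)\,e_J .
\]
The $P_{\mu}$ are homogeneous for the multigrading $(\deg_1,\ldots,\deg_p)$.
So the homogeneous components of $\varphi$ are primitive, and we may assume that $\varphi$ is homogeneous.
For $i \geq 1$ the commutation relation gives
\[
P_{\mu}L_{\mu}^i\varphi=i\,(8-i-\deg_{\mu}\varphi)\,L_{\mu}^{i-1}\varphi .
\]
Since $\deg_{\mu}\varphi \leq 4$, the scalar is non-zero for $1 \leq i \leq 3$.

Put $\psi=L^d\varphi$, where $L^d=\prod_{\mu}L_{\mu}^{d_{\mu}}$. Then
\[
f_{\psi}\Big(\sum_{\mu} y_{\mu}\delta_{\mu}+z\Big)
=\Big\langle \exp\Big(\sum_{\mu} y_{\mu}P_{\mu}\Big)\psi, \ \exp z \Big\rangle
=\sum_{d'}\kappa_{d'}\,y^{d'}f_{L^{d-d'}\varphi}(z),
\]
where $0 \leq d'_{\mu} \leq d_{\mu}$ and the $\kappa_{d'}$ are non-zero constants.
The term indexed by $d'$ is homogeneous of degree $j+\sum_{\mu}(d_{\mu}-d'_{\mu})$ in $z$.
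Hence $f_{\psi}/\kappa_d$ is a lift of $y^df_{\varphi}(z)$.
\end{proof}

\section{Linear sections and stable rationality}

In this section, we construct a short anisotropic system for $W$.
Until the end of the proof of Proposition \ref{key prop}, we assume
\begin{equation}\label{large}
k>300\log_2N,
\end{equation}
and we put $s=\lceil \log_2N \rceil$.
Then $\log_2N>8$ and $k>112s+1$.

\subsection{Preliminary}

Let $I' \subset I$ be a subset, and let $\alpha:I' \to (\Q \cap [0,1))^s$ be a map.
The \textit{weight} of a subset $J \subset I'$ is $\alpha(J)=\sum_{i \in J}\alpha(i) \in \Q^s$.
For an edge $\ep=\{i,j\} \subset I'$, we call
\[
\alpha(i)+\alpha(j) \bmod \Z^s
\qquad \text{and} \qquad
\pm(\alpha(i)-\alpha(j)) \bmod \Z^s
\]
the \textit{colour} and the \textit{difference} of $\ep$.
The difference is only defined up to sign.
For $C \subset (\Q/\Z)^s$, we write $2C=\{2\gamma \mid \gamma \in C\}$.

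\begin{lem}\label{colouring}
There are subsets $I_1,I_2 \subset I$, maps $\alpha_{\beta}:I_{\beta} \to (\Q \cap [0,1))^s$ for $\beta=1,2$,
and a marking of size $4s$, with the following properties.
\begin{itemize}
\item[(1)] Every edge is contained in exactly one of $I_1$ and $I_2$.
\item[(2)] Distinct edges in $I_{\beta}$ of the same colour are disjoint.
\item[(3)] The marked edges are contained in $I_2$.
They all have the same weight, and their differences are pairwise distinct.
\item[(4)] If $C_{\beta}$ is the set of colours of the edges in $I_{\beta}$, then
\[
|C_1|+|2C_1|+|C_2|+|2C_2| \leq m+5\sqrt{k}+224s+2 .
\]
\end{itemize}
\end{lem}

\begin{proof}
We identify $(\Q/\Z)^s$ with its set of representatives in $[0,1)^s$.

In case (S), put $I_1=\emptyset$, $I_2=I$, $m_1=0$ and $m_2=n$.
In case (G), take $h$ with $k \leq 2^h<2k$, and write $m=m_1+m_2$,
where $m_1 \geq 0$ is divisible by $2^h$ and $k \leq m_2<k+2^h$.
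Let $I_1$ consist of all rows and $m_1$ of the columns,
and let $I_2$ consist of all rows and the other $m_2$ columns.
In both cases (1) holds, and $k \leq m_2<3k$.

To define $\alpha_1$ in case (G), take a subgroup $H$ of order $2^h$ in $(\frac12\Z/\Z)^s$.
Let $\alpha_1$ map the rows injectively into $H$,
and the columns of $I_1$ bijectively onto a union of cosets of $H$ in $(\frac12\Z/\Z)^s$.
This is possible because $2^s \geq N$.
All colours lie in this union of cosets.
Hence $|C_1| \leq m_1$ and $|2C_1| \leq 1$.

To define $\alpha_2$, put $b_0=\max\{\lceil \sqrt{k} \rceil,112s+1\}$, so that $b_0 \leq k \leq m_2$.
Let $a \geq 0$ be the largest integer with $2^ab_0 \leq m_2$, and put $b=\lceil m_2/2^a \rceil$.
Then
\[
b_0 \leq b \leq 2b_0, \qquad 2^a<3\sqrt{k}, \qquad m_2 \leq 2^ab \leq m_2+2^a-1 .
\]
Also $a+1 \leq s$, since $2^{a+1} \leq m_2 \leq N$.
Consider the group
\[
\Gamma=\big(\tfrac1b\Z/\Z\big) \times \big(\tfrac12\Z/\Z\big)^a \times \{0\} \subset (\Q/\Z)^s
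\]
of order $2^ab$.
Choose pairwise disjoint edges $\{\rho_i,\rho_i'\} \subset I_2$ for $1 \leq i \leq 28s$,
where $\rho_i$ is a row in case (G),
and divide them into $4s$ sets of seven. This is our marking. Set
\[
\alpha_2(\rho_i)=(i/b,0,\ldots,0), \qquad \alpha_2(\rho_i')=(1-i/b,0,\ldots,0).
\]
These $56s$ values are distinct because $b>112s$.
As $|\Gamma| \geq m_2 \geq k$, we can extend $\alpha_2$ to a map $I_2 \to \Gamma$ which is injective in case (S),
and is injective on the rows and on the columns separately in case (G).

Property (2) follows from the injectivity of the maps chosen.
The $i$-th marked edge has weight $(1,0,\ldots,0)$ and difference $\pm(2i/b,0,\ldots,0)$.
For $i \neq i'$ we have $0<|2i \pm 2i'|<b$, which proves (3).
Finally $|C_2| \leq m_2+2^a-1$ and $|2C_2| \leq |2\Gamma| \leq b$.
So the sum in (4) is at most $m+2^a+2b_0$,
and (4) follows from $b_0 \leq \sqrt{k}+112s+1$.
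\end{proof}

Fix these data, and use the coordinates of Definition \ref{def of marking} with $p=4s$.
Let $V \subset \A^v$ be the subspace on which $z_{\ep}=0$ for every marked edge $\ep$.
It is defined by $24s$ coordinates.

For the rest of this subsection we fix $\beta \in \{1,2\}$ and write $\alpha=\alpha_{\beta}$.
For $\gamma \in C_{\beta}$, let $\cale_{\gamma}$ be the set of unmarked edges in $I_{\beta}$ of colour $\gamma$.
By (2) we have $|\cale_{\gamma}| \leq k \leq 2^s$.
We call a four-element set $J \subset I_{\beta}$ \textit{relevant}
if it is the union of two edges in the same $\cale_{\gamma}$.

If a relevant set $J$ contains a marked edge, then $e_J$ is not primitive.
The next lemma repairs this without changing the products of two coordinates of the same colour.

\begin{lem}\label{correction}
For every relevant $J$ there is a primitive $\varphi_J \in \Lambda$ of degree four such that
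$(f_{\varphi_J}-f_{e_J})|_V$ is a linear combination of monomials $z_{\ep}z_{\ep'}$,
where $\ep,\ep'$ are edges in $I_{\beta}$ of different colours and $\alpha(\ep)+\alpha(\ep')=\alpha(J)$.
\end{lem}

\begin{proof}
If $J$ contains no marked edge, we take $\varphi_J=e_J$.
Suppose that $J$ contains a marked edge $\pi \in D_{\mu}$, so that $\beta=2$.
The complement $\theta=J \setminus \pi$ is an edge.

We use the following observation.
Let $\{i,i'\}$ and $\{j,j'\}$ be disjoint edges in $I_2$.
If $\{i,j\}$ and $\{i',j'\}$ are edges of the same colour,
then $\alpha(i)-\alpha(i') \equiv \alpha(j')-\alpha(j)$, so $\{i,i'\}$ and $\{j,j'\}$ have the same difference.

Since $J$ is relevant and $\pi$ is marked, the observation shows that $\pi$ and $\theta$ have the same difference.
By (3), $\theta$ is unmarked.
At most three edges of $D_{\mu}$ meet $J$, so we can choose $\pi^* \in D_{\mu}$ disjoint from $J$.
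Put $J^*=\pi^* \cup \theta$.
Write $e_J=\pm e_{\pi}e_{\theta}$ and, with the same sign, define
\[
\varphi_J=\pm(e_{\pi}-e_{\pi^*})e_{\theta}.
\]
Marked edges are disjoint and $\theta$ is unmarked.
Hence $\pi$ is the only marked edge in $J$, and $\pi^*$ is the only one in $J^*$.
Therefore $P_{\mu}\varphi_J=\pm(e_{\theta}-e_{\theta})=0$, and $P_{\mu'}\varphi_J=0$ for $\mu' \neq \mu$.

We have $f_{\varphi_J}-f_{e_J}=\pm f_{e_{J^*}}$, and $\alpha(J^*)=\alpha(J)$ by (3).
The monomial $z_{\pi^*}z_{\theta}$ of $f_{e_{J^*}}$ vanishes on $V$.
By (3), the difference of $\pi^*$ is not that of $\theta$.
So by the observation, the two edges in any other partition of $J^*$ have different colours.
\end{proof}

Let $Z \subset \A^{4s}$ be defined by
\[
g_i=y_{2s+i}^2-y_i^3-1 \qquad (1 \leq i \leq 2s).
\]
It is a product of $2s$ affine elliptic curves, and it satisfies i) of Definition \ref{def of system}.
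Let $Z_0$ be the product of the last $s$ factors, and put $K=\C(Z)$ and $K_0=\C(Z_0)$.

On the $i$-th factor, $y_i$ is a local parameter at the point $(y_i,y_{2s+i})=(0,1)$.
Expand functions in $y_1,\ldots,y_s$ at these points, with coefficients in $K_0$,
and take the lexicographically smallest exponent.
This defines a valuation
\[
\nu:K^{\times} \to \Z^s
\]
which is trivial on $K_0$ and has residue field $K_0$.
For $d \in \Z^s$ we now write $y^d=y_1^{d_1}\cdots y_s^{d_s}$, so that $\nu(y^d)=d$.
In the same way, $y_{s+1},\ldots,y_{2s}$ define a valuation $\nu_0:K_0^{\times} \to \Z^s$.

Let $\cald$ be the finite dimensional $\C$-vector space of families $h=(h_J)$ indexed by the relevant sets,
where each $h_J$ is a linear combination of squarefree monomials in $y_{s+1},\ldots,y_{2s}$.
For $h \in \cald$ and $\gamma \in C_{\beta}$, consider the quadratic form
\[
Q_{\gamma,h}(\xi)=\sum_{\{\ep,\ep'\} \subset \cale_{\gamma}}\chi(\ep,\ep')\,h_{\ep \cup \ep'}\,\xi_{\ep}\xi_{\ep'}
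\]
on $K_0^{\cale_{\gamma}}$.
Here $\ep \neq \ep'$, and $\chi(\ep,\ep')=\pm1$ is the coefficient of $\omega_{\ep}\omega_{\ep'}$ in $f_{e_{\ep \cup \ep'}}$.

\begin{lem}\label{one colour}
There is $h \in \cald$ such that, for every $\gamma \in C_{\beta}$, the equations
\[
\sum_{\ep \in \cale_{\gamma}}\xi_{\ep}=0, \qquad Q_{\gamma,h}(\xi)=0
\]
have no non-zero solution over $K_0$.
\end{lem}

\begin{proof}
Let $B_{\gamma} \subset \cald$ be the set of $h$ for which there is a non-zero solution.
Clearing denominators, we may look for solutions with entries in the coordinate ring $\C[Z_0]$.
This ring is an increasing union of finite dimensional subspaces $U_1,U_2,\ldots$.
For each $i$, the pairs $(h,[\xi])$ satisfying the equations form a closed subset of
$\cald \times \P(U_i^{\cale_{\gamma}})$, and its image in $\cald$ is closed.
So $B_{\gamma}$ is a countable union of closed subsets.
Since $\C$ is uncountable, it suffices to prove $B_{\gamma} \neq \cald$ for each single $\gamma$.

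As $|\cale_{\gamma}| \leq 2^s$, we can choose distinct squarefree monomials $x_{\ep}$ in $y_{s+1},\ldots,y_{2s}$
for $\ep \in \cale_{\gamma}$.
The edges of $\cale_{\gamma}$ are disjoint, so a pair of them is determined by its union.
Hence there is $h \in \cald$ with $\chi(\ep,\ep')h_{\ep \cup \ep'}=x_{\ep}+x_{\ep'}$ for all these pairs.
Then
\[
Q_{\gamma,h}(\xi)=\Big(\sum_{\ep} x_{\ep}\xi_{\ep}\Big)\Big(\sum_{\ep} \xi_{\ep}\Big)-\sum_{\ep} x_{\ep}\xi_{\ep}^2 .
\]
The non-zero terms of the last sum have values under $\nu_0$ which are distinct modulo $2\Z^s$.
So this sum vanishes only for $\xi=0$, and $h \notin B_{\gamma}$.
\end{proof}

\subsection{Proof of Theorems \ref{main Gr} and \ref{main S}}

Lemma \ref{one colour} handles the colours one at a time.
We now add up the quadratic forms of all colours $\gamma$ which have the same $2\gamma$.
The valuation $\nu$ prevents cancellation between them.

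\begin{prop}\label{key prop}
Under the assumption \eqref{large}, $W$ has an anisotropic system of length at most $m+5\sqrt{k}+250s+2$.
\end{prop}

\begin{proof}
We take $g_1,\ldots,g_{2s}$, which lie in $\ini_0(W)$ by Lemma \ref{lifting} with $\varphi=1$,
and the $24s$ coordinates defining $V$, which lie in $\ini_1(W)$.
For each $\beta \in \{1,2\}$, we choose $h$ as in Lemma \ref{one colour} and add the forms
\begin{align*}
\ell_{\gamma}&=\sum_{\ep \in \cale_{\gamma}}y^{\lfloor \alpha(\ep) \rfloor}z_{\ep} && (\gamma \in C_{\beta}),\\
q_{\vartheta}&=\sum_{\substack{J \text{ relevant} \\ \alpha(J) \equiv \vartheta \bmod \Z^s}}
h_J\,y^{\lfloor \alpha(J) \rfloor}f_{\varphi_J}(z) && (\vartheta \in 2C_{\beta}).
\end{align*}
The element $e_{\ep}$ is primitive for an unmarked edge $\ep$, and $\varphi_J$ is primitive by Lemma \ref{correction}.
All exponents of the $y_{\mu}$ lie in $\{0,1,2,3\}$, because $\alpha$ takes values in $[0,1)^s$.
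Hence $\ell_{\gamma} \in \ini_1(W)$ and $q_{\vartheta} \in \ini_2(W)$ by Lemma \ref{lifting}.
The bound on the number of forms follows from Lemma \ref{colouring} (4).

It remains to verify ii) of Definition \ref{def of system}.
Suppose that $z \in K^v$ is a non-zero common zero.
Then $z \in V(K)$, and we can fix $\beta$ such that $z_{\ep} \neq 0$ for some edge $\ep \subset I_{\beta}$.
Put
\[
\lambda=\min\{ \, \nu(z_{\ep})+\alpha(\ep) \mid \ep \subset I_{\beta}, \ z_{\ep} \neq 0 \, \} \in \Q^s,
\]
and let $\gamma$ be the class of $\lambda$ modulo $\Z^s$.
Since $\nu$ takes values in $\Z^s$, the minimum is attained only at edges of colour $\gamma$.
For $\ep \in \cale_{\gamma}$ we have $\alpha(\ep)-\lambda \in \Z^s$, and $y^{\alpha(\ep)-\lambda}z_{\ep}$ lies in the valuation ring of $\nu$.
Let $\xi_{\ep} \in K_0$ be its residue. Then $\xi=(\xi_{\ep})_{\ep \in \cale_{\gamma}}$ is non-zero.

For $\ep \in \cale_{\gamma}$ we have $\lfloor \alpha(\ep) \rfloor-\lfloor \lambda \rfloor=\alpha(\ep)-\lambda$.
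So dividing the equation $\ell_{\gamma}(z)=0$ by $y^{\lfloor \lambda \rfloor}$ and taking residues, we obtain
\[
\sum_{\ep \in \cale_{\gamma}}\xi_{\ep}=0 .
\]
Similarly, dividing $q_{2\gamma}(z)=0$ by $y^{\lfloor 2\lambda \rfloor}$ gives
\[
\sum_{\substack{J \text{ relevant} \\ \alpha(J) \equiv 2\gamma \bmod \Z^s}}h_J\,y^{\alpha(J)-2\lambda}f_{\varphi_J}(z)=0 .
\]
By \eqref{pfaffian} and Lemma \ref{correction},
every monomial $z_{\ep}z_{\ep'}$ of $f_{\varphi_J}|_V$ has $\ep,\ep' \subset I_{\beta}$ and $\alpha(\ep)+\alpha(\ep')=\alpha(J)$.
Hence
\[
\nu\big(y^{\alpha(J)-2\lambda}z_{\ep}z_{\ep'}\big)
=\big(\nu(z_{\ep})+\alpha(\ep)-\lambda\big)+\big(\nu(z_{\ep'})+\alpha(\ep')-\lambda\big) \geq 0,
\]
and equality is possible only if $\ep,\ep' \in \cale_{\gamma}$.
By Lemma \ref{correction}, a monomial with $\ep,\ep' \in \cale_{\gamma}$ occurs exactly when $\ep \neq \ep'$ and $J=\ep \cup \ep'$,
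and its coefficient in $f_{\varphi_J}|_V$ is $\chi(\ep,\ep')$.
Each such $J$ is relevant and has $\alpha(J) \equiv 2\gamma$.
Taking residues therefore gives $Q_{\gamma,h}(\xi)=0$.
This contradicts Lemma \ref{one colour}.
\end{proof}

Combining this with the criterion of Section 3, we obtain the main result.

\begin{thm}[=Theorems \ref{main Gr} and \ref{main S}]\label{main thm}
Let $M,k,m,N$ be as in case \textup{(G)} or \textup{(S)},
and let $X$ be a very general linear section of $M$ of codimension $c<\dim M$.
\begin{itemize}
\item[(1)] If $c \leq N-k$ in case \textup{(G)}, or $c \leq n-1$ in case \textup{(S)}, then $X$ is rational.
\item[(2)] If $c \geq m+5\sqrt{k}+300\log_2N$, then $X$ is not retract rational.
\end{itemize}
\end{thm}

\begin{proof}
Part (1) is Lemma \ref{rational}. We prove (2).

If $c \geq N$, then $\omega_X$ has a non-zero section by adjunction.
So $X$ is not unirational, and hence not retract rational.

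Suppose that $c<N=m+k$. Then the hypothesis implies \eqref{large}.
Since $s<\log_2N+1$ and $\log_2N>8$, we have $250s+2<300\log_2N$.
Thus Proposition \ref{key prop} provides an anisotropic system of length at most $c$.
Moreover $|\cale| \geq km/3 \geq 100m \geq 50N$, so that $v=|\cale|-4s \geq N>c$.
The assertion follows from Proposition \ref{criterion}.
\end{proof}

\begin{rem}\label{springer}
We explain why many quadratic forms are used.
Suppose that $r$ linear forms and one linear combination $q$ of $2 \times 2$ minors, over a field of characteristic zero,
have no non-zero common zero among the $k \times m$ matrices.
The quadric $\{q=0\}$ contains the Segre variety $\P^i \times \P^{r-i}$ whenever $0 \leq i<k$ and $0 \leq r-i<m$.
Intersecting with the $r$ hyperplanes gives a zero-cycle of degree $\binom{r}{i}$ on an anisotropic quadric.
By Springer's theorem, an anisotropic quadric has no point of odd degree, so all these binomial coefficients are even.
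For $k=m=2^j+1$ this forces $r \geq 2^{j+1}=N-2$, which excludes almost the whole Fano range.
Proposition \ref{criterion} allows several quadratic forms, and it asks only for the absence of rational points,
so this parity restriction does not apply to it.
\end{rem}

\begin{rem}
We have not optimized the constants $5$ and $300$.
The logarithmic term comes from the marked edges and the equations of $Z$,
whose function field supplies the coefficients of the forms.
We do not know whether the whole error term $5\sqrt{k}+300\log_2N$ can be replaced by an absolute constant.
\end{rem}

\begin{thebibliography}{BBPZ}

\bibitem[BBPZ]{BBPZ}
C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang,
\textit{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[BCV1]{BCV1}
M. Bolognesi, C. Ciliberto and A. Verra,
\textit{On Fano varieties of index one that are linear sections of Grassmannians of lines}, arXiv:2609.21503.

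\bibitem[BCV2]{BCV2}
M. Bolognesi, C. Ciliberto and A. Verra,
\textit{On linear sections of Grassmannians}, arXiv:2610.11925.

\bibitem[Ch]{Ch}
C. Chevalley, \textit{The algebraic theory of spinors}, Columbia University Press, 1954.

\bibitem[CG]{CG}
C. H. Clemens and P. A. Griffiths,
\textit{The intermediate Jacobian of the cubic threefold}, Ann. of Math. (2) \textbf{95} (1972), 281--356.

\bibitem[CP]{CP}
J.-L. Colliot-Th\'el\`ene and A. Pirutka,
\textit{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

\bibitem[CS]{CS}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc,
\textit{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{10} (1977), 175--229.

\bibitem[EGS]{EGS}
P. Engel, O. de Gaay Fortman and S. Schreieder,
\textit{Matroids and the integral Hodge conjecture for abelian varieties}, preprint, 2025.

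\bibitem[Ho]{Ho}
J. Hotchkiss, \textit{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[It]{It}
A. Ito, \textit{Okounkov bodies and Seshadri constants}, Adv. Math. \textbf{241} (2013), 246--262.

\bibitem[Ko]{Ko}
J. Koll\'ar, \textit{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem[Ku]{Ku}
A. Kuznetsov, \textit{On linear sections of the spinor tenfold. I}, Izv. Math. \textbf{82} (2018), 694--751.

\bibitem[LZ]{LZ}
J. Lange and G. Zhang, \textit{Torsion order and irrationality of complete intersections}, arXiv:2510.24258.

\bibitem[Sc]{Sc}
S. Schreieder, \textit{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[UT]{UT}
\textit{Stably irrational universal torsors over geometrically rational surfaces}, arXiv:2612.51127.

\bibitem[Vo]{Vo}
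C. Voisin, \textit{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\bibitem[Yo]{Yo}
T. Yoshino, \textit{Stable rationality of hypersurfaces of mock toric variety II}, arXiv:2407.03354.

\bibitem[Yu]{Yu}
S. Yuzvinsky, \textit{Orthogonal pairings of Euclidean spaces}, Michigan Math. J. \textbf{28} (1981), 131--145.

\end{thebibliography}

\end{document}
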